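# Dense orbits and ergodic open sets in PSL₂ℂ character varieties of closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Souto and Storm found a nowhere dense subset of the boundary of quasi-Fuchsian space on which the mapping class group is topologically transitive. We determine the largest topologically transitive closed set containing theirs. It contains the whole boundary, and it is the closure of an open subset of the character variety on which the action is ergodic. We also prove that the action is topologically transitive on the entire component of characters that do not lift to SL₂ℂ.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge2$, let $\Gamma=\pi_1S$, and let $\mathrm{Mod}(S)$ be the orientation-preserving mapping class group. The variety $X$ of $\mathrm{PSL}_2\mathbb C$-characters of $\Gamma$ has two components [G2]. Characters in $X_0$ lift to $\mathrm{SL}_2\mathbb C$, and those in $X_1$ do not. We use the symplectic volume on $X$, which is in the Lebesgue class.

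The action of $\mathrm{Mod}(S)$ on quasi-Fuchsian space $\mathcal Q\subset X_0$ is properly discontinuous. Goldman conjectured that it is ergodic on the rest, that is, on $X_0\setminus\mathcal Q$ and on $X_1$; see [Ca].

### Previous results

Let $\mathcal C\subset\partial\mathcal Q$ be the set of Kleinian surface groups with no conformally compact end. Souto and Storm [SS] proved that the action on $\overline{\mathcal C}$ is topologically transitive, and that a generic orbit closure in $\partial\mathcal Q$ contains $\overline{\mathcal C}$. They also proved that $\overline{\mathcal C}$ is nowhere dense in $\partial\mathcal Q$. Lee [Le] proved that no domain of discontinuity meets $\partial\mathcal Q$.

More is known in neighbouring settings.

- Ergodicity holds on the unitary locus [G3] and on various components of the $\mathrm{PSL}_2\mathbb R$ locus [MW, Li, Wa]. These loci have measure zero in $X$.
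- For free groups of rank at least three, Gelander and Minsky [GM] found an open set on which the automorphism group is ergodic.
- For the cubic surfaces attached to the one-holed torus and the four-holed sphere, Rebelo and Roeder [RR] proved that the Julia set has a dense orbit, and has interior for certain parameters.

To my knowledge, neither an orbit closure with interior nor an ergodic component of positive measure was known in $X$.

### New results

For $\varepsilon\in\{0,1\}$, let $J_\varepsilon$ be the closure of the set of characters in $X_\varepsilon$ that send some essential simple closed curve to a non-loxodromic element.

**Theorem.** *Let $G\le\mathrm{Mod}(S)$ contain a nonzero power of every Dehn twist; for example, let $G$ have finite index.*

1. *The set $J_\varepsilon$ is the closure of a nonempty $G$-invariant open set $U_\varepsilon\subset X_\varepsilon$ on which $G$ acts ergodically.*
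2. *The points with $\overline{G\rho}=J_\varepsilon$ form a dense $G_\delta$ in $J_\varepsilon$ and have full measure in $U_\varepsilon$.*
3. *The set $J_0$ contains $\partial\mathcal Q$ and all unitary characters in $X_0$. Every orbit closure that meets $J_0$ is contained in $J_0$.*
4. *$J_1=X_1$. Thus $G$ is topologically transitive on all of $X_1$, and ergodic on a dense open subset of $X_1$.*

So a single orbit accumulates on the whole of $\partial\mathcal Q$ and is dense in an open subset of $X_0$. By (3), $J_0$ is the largest orbit closure containing $\overline{\mathcal C}$. Part (4) is the topological form of Goldman's conjecture for $X_1$.

The next consequence extends the theorem of [SS] on invariant meromorphic functions to real-analytic functions.

**Corollary.** *Let $D$ be a connected $G$-invariant open subset of the smooth locus of $X$ that meets $\partial\mathcal Q$ or $X_1$. Every $G$-invariant real-analytic function on $D$ is constant.*

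The full conjecture is not proved here. By the theorem, it is equivalent to the assertion that $X\setminus(\mathcal Q\cup U_0\cup U_1)$ is null for $G=\mathrm{Mod}(S)$.

### Origin of the methods

The use of twists about elliptic curves comes from [G3, GX, MW, RR]. Minimizing energy over conformal structures goes back to [SY, SU], and was used for $\mathrm{PSL}_2\mathbb R$ in [Li]. Obtaining flows from maps close to the identity is in the spirit of [LR, RR]. The use of pseudodifferential operators in Section 6 is inspired by DeWitt and Dolgopyat [DD]; see also [DDZ].

## 2. Conventions and twist flows

Let $S^\circ$ be $S$ minus a point, and put $n=3g-3$. Let $M=M_\varepsilon$ be the variety of $\mathrm{SL}_2\mathbb C$-characters of $\pi_1S^\circ$ with peripheral holonomy $(-1)^\varepsilon I$. It is an irreducible affine variety of dimension $2n$ [RBC, Hi]. The irreducible characters form a smooth Zariski open set $M^*$, with a holomorphic symplectic form $\omega$ invariant under $\mathrm{Mod}(S^\circ)$.

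The variety $X_\varepsilon$ is the quotient of $M$ by the finite group $H^1(S;\pm1)$. It therefore suffices to work on $M$. From now on $G$ denotes the preimage of the given group in $\mathrm{Mod}(S^\circ)$, and $J\subset M$ denotes the preimage of $J_\varepsilon$.

A *curve* is a simple closed curve in $S^\circ$ that is essential in $S$. Its trace function is $f_c$. Isotopy classes and intersection numbers $i(c,d)$ are taken in $S$; an isotopy in $S$ changes $f_c$ at most by a sign. Curves *cross* if $i(c,d)>0$. We use four standard facts.

**(A)** The traces of finitely many nonseparating curves generate $\mathbb C[M]$; compare [GX]. Indeed, traces of products of at most three distinct standard generators suffice. The trace identities allow us to reorder and invert the factors, and one such choice is simple and nonzero in homology.

**(B)** Let $H_c=\{f_c,\cdot\}$ be the Hamiltonian vector field of $f_c$. With a suitable normalization of $\omega$, its flow inserts $\exp\bigl(t(\rho(c)-\rho(c)^{-1})\bigr)$ at each crossing with $c$ [G1]. This flow is defined for all $t\in\mathbb C$, and its orbits are the *$c$-twist orbits*. Flows of disjoint curves commute and preserve each other's traces.

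Suppose $\rho(c)$ has distinct eigenvalues $\lambda^{\pm1}$. For $w\in\mathbb C^*$, let $\Phi_c^w\rho$ be the result of inserting the matrix with the same eigenvectors and eigenvalues $w^{\pm1}$. Then $\zeta\mapsto\Phi_c^{e^\zeta}$ is the Hamiltonian flow of $\log\lambda$. The Dehn twist, in the appropriate direction, satisfies
$$T_c^k\rho=\Phi_c^{\lambda^k}\rho .$$
If $a$ and $b$ meet once, then
$$\{f_a,f_b\}=\pm(2f_{ab}-f_af_b).\tag{2.1}$$

**(C)** For a pants decomposition $c_1,\dots,c_n$, the map $(f_{c_1},\dots,f_{c_n}):M\to\mathbb C^n$ is dominant. Over a dense Zariski open set, each fibre is a single orbit of the $n$ commuting twist flows. These are the complex Fenchel–Nielsen coordinates.

**(D)** Faithful representations $\Gamma\to\mathrm{PSL}_2\mathbb C$ are dense in both components [DK]. Call $\rho\in M$ *generic* if its projectivization is faithful and $f_c(\rho)\neq\pm2$ for every curve $c$. The non-generic points then lie in countably many proper subvarieties.

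**Lemma 1.** *If $\rho$ is generic and $m=i(c,d)>0$, then*
$$f_d(\Phi_c^w\rho)=\sum_{k=-m}^mA_kw^k\qquad\text{with }A_mA_{-m}\neq0.$$
*In particular, $f_d$ takes every complex value on the $c$-twist orbit, and $\{f_c,f_d\}\not\equiv0$.*

*Proof.* In the universal cover of $S$, one period of the axis of $d$ crosses $m$ lifts of $c$. Up to a fixed sign,
$$f_d(\Phi_c^w\rho)=\operatorname{tr}\Bigl(\prod_{j=1}^m\bigl(wP_j+w^{-1}(1-P_j)\bigr)\,\rho(d)\Bigr),$$
where $P_j$ is an eigenprojection of the holonomy of the $j$-th lift. Put $P_{m+1}=\rho(d)P_1\rho(d)^{-1}$.

The $P_j$ have rank one, so $A_m$ vanishes only if some $P_jP_{j+1}=0$. The holonomies of two distinct lifts would then share an eigenvector. This is impossible, since by faithfulness they generate a nonabelian free group. The same argument applies to $A_{-m}$. ∎

## 3. Invariant open sets spread over $J$

Set
$$E_c=\{\rho\in M^*: f_c(\rho)\in(-2,2),\ df_c(\rho)\ne0\}.$$
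This is a real hypersurface, invariant under the $c$-twist flow. A proper subvariety has real codimension at least two, so generic points are dense in $E_c$.

We have $J=\overline{\bigcup_cE_c}$. Indeed, suppose $f_c(\rho)\in[-2,2]$. Choose a holomorphic disc through $\rho$ on which $f_c$ is nonconstant and whose other points lie in $M^*\cap\{df_c\neq0\}$. The open mapping theorem gives $\rho\in\overline{E_c}$.

**Lemma 2.** *Let $V$ be open and $G$-invariant, let $\rho\in V\cap E_c$, and let $\rho'$ lie on the $c$-twist orbit of $\rho$. Then $\rho'\in\overline V$. If $f_d$ is nonconstant on this orbit, then $\rho'$ is a limit of points of $V$ at which $f_d=f_d(\rho')$.*

*Proof.* Choose a holomorphic disc $z\mapsto\rho_z$ in $V$, centred at $\rho$, with $\lambda(\rho_z)=\lambda(\rho)e^z$. Since $|\lambda(\rho)|=1$, there are $k_j\to\infty$ with $T_c^{k_j}\in G$ and $\lambda(\rho)^{k_j}\to1$. By (B), the $V$-valued maps
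$$\zeta\mapsto T_c^{k_j}\rho_{\zeta/k_j}$$
converge locally uniformly on $\mathbb C$ to $\zeta\mapsto\Phi_c^{e^\zeta}\rho$. This proves the first assertion, and Hurwitz's theorem gives the second. ∎

**Proposition 3.** *If a $G$-invariant open set $V\subset M$ meets $J$, then $J\subset\overline V$.*

*Proof.* **Step 0: reduction to one curve.** The set $V$ contains a generic point of some $E_c$. By Lemmas 1 and 2, every curve $d$ crossing $c$ has the following property:

$(*)$ On $V\cap E_d$, the function $f_d$ takes all but finitely many values in $(-2,2)$.

Here we discard the critical values of the Laurent polynomial. Any two curves are crossed by a third, so repeating the argument gives $(*)$ for every curve $d$.

Fix a nonseparating curve $a$. It suffices to prove $E_a\subset\overline V$. For if $B$ is any open set meeting $J$, then $GB$ meets $E_a$, by $(*)$ applied to $GB$. Hence $GB$ meets $V$, and so does $B$.

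For each curve $c$, let $V_c$ be the union of the $c$-twist orbits through $V\cap E_c$. It is open in $E_c$. Let $Y_c$ be its closure in $E_c$. By Lemma 2, $Y_c\subset\overline V$. We shall prove $Y_a=E_a$.

**Step 1: a new flow.** Let $b$ meet $a$ once, and let $\delta$ be the boundary of a regular neighbourhood of $a\cup b$. We claim that $Y_a$ is invariant under the complex flow of $H_\delta$.

Write $x=f_a$, $y=f_b$, $\kappa=f_\delta$ and $p=\{x,y\}$. Equation (2.1) and the commutator trace identity give
$$p^2=(x^2-4)(y^2-4)+4(\kappa-2).\tag{3.1}$$
Let $N=\{x,y\in(-2,2),\ \kappa\notin\mathbb R\}$. On $N$ we have $p^2\notin\mathbb R$, so $p\ne0$. Thus $N$ is a real submanifold contained in $E_a\cap E_b$.

We first show that $Y_a\cap N=Y_b\cap N$. Suppose $\rho_j\in V_a$ and $\rho_j\to\rho\in N$. Since $H_ay=p\neq0$ at $\rho$, we may move $\rho_j$ slightly along its $a$-twist orbit so that $y(\rho_j)=y(\rho)$. By Lemma 2, $\rho_j$ is then a limit of points of $V\cap E_b$. Hence $\rho\in Y_b$. The other inclusion is symmetric. Call the common set $Y$; it is closed in $N$.

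Put $\xi=H_a/p$ and $\eta=-H_b/p$. Then $\xi x=\eta y=0$ and $\xi y=\eta x=1$, and both fields annihilate $\kappa$. Their local real-time flows preserve $N$ and move along twist orbits, so they preserve $Y$. Since $Y$ is closed, the flows of their iterated brackets preserve it too.

By (3.1), $[H_a,H_b]=\{p,\cdot\}$ equals $(2/p)H_\delta$ modulo $H_a$ and $H_b$. Also $[\xi,\eta]$ annihilates $x$ and $y$. Therefore
$$[\xi,\eta]=-2p^{-3}H_\delta,\qquad[\xi,[\xi,\eta]]=6y(x^2-4)p^{-5}H_\delta .$$
Both coefficients are constant along the flow of $H_\delta$. When $y\ne0$ their ratio is not real. So $Y\cap\{y\neq0\}$ is invariant under the full complex flow of $H_\delta$.

By (C), the generic points of $V_a$ with $\kappa\notin\mathbb R$ are dense in $Y_a$. By Lemma 1, the $a$-twist orbit of such a point meets $Y\cap\{y=1\}$. The flows of $H_a$ and $H_\delta$ commute, so the claim follows by taking closures.

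**Step 2: these flows span.** Let $\mathcal D$ be the set of all curves $\delta$ obtained as $b$ varies. We claim that $H_a$ and the $H_\delta$, $\delta\in\mathcal D$, span $\ker df_a$ at some point.

At a generic point, let $v$ be a tangent vector annihilated by all $df_\delta$. Let $c$ be disjoint from $a$ and not isotopic to it. Some $\delta\in\mathcal D$ crosses $c$, because $\mathcal D$ is invariant under the mapping class group of $S\setminus a$. Each function $f_\delta\circ T_c^j=\sum_kA_k\lambda^{kj}$ is the trace of a member of $\mathcal D$. Differentiating gives
$$\sum_k\bigl(dA_k(v)+jkA_k\,d\log\lambda(v)\bigr)\lambda^{kj}=0\qquad(j\in\mathbb Z).$$
Since $\lambda$ is not a root of unity, the sequences $(\lambda^{kj})_j$ and $(j\lambda^{kj})_j$ are linearly independent. As $A_m\neq0$, we get $df_c(v)=0$. So $df_c$ lies in the span of the $df_\delta$.

Choose a pants decomposition $c_1=a,c_2,\dots,c_n$, and curves $d_i$ that cross $c_i$ and are disjoint from the other $c_j$. By Lemma 1, there is a generic point at which every $\{f_{c_i},f_{d_i}\}$ is nonzero. There the $2n$ differentials $df_{c_i},df_{d_i}$ are independent: evaluate a linear relation first on the $H_{c_j}$ and then on the $H_{d_j}$.

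All of these except possibly $df_{d_1}$ lie in the span of $df_a$ and the $df_\delta$. So the corresponding Hamiltonian fields span a space of dimension at least $2n-1$. They lie in $\ker df_a$, which proves the claim.

**Step 3: connectedness.** Choose a nonempty Zariski open set $O\subset M^*$ on which the fields of Step 2 span $\ker df_a$ and the map in (C) is a submersion. Choose it to lie over the good open set in (C).

This map is open on $O$, has connected fibres, and has Zariski open image. Hence each nonempty level set $O_t=O\cap\{f_a=t\}$ is connected.

For $t\in(-2,2)$, Steps 1 and 2 show that the closed set $Y_a\cap O_t$ is also open in $O_t$. It is nonempty for a dense set of $t$, by $(*)$ and the density of $O\cap E_a$ in $E_a$. The union of these $O_t$ is dense in $E_a$. Hence $Y_a=E_a$. ∎

## 4. The complement of $J$

Let $F=M\setminus J$. A reducible character has trace $2$ on separating curves, so $F\subset M^*$.

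On $F$ every $f_c$ omits $[-2,2]$. So the eigenvalue $\lambda_c$ with $|\lambda_c|>1$ is holomorphic, and the translation length $\ell_c=2\log|\lambda_c|$ is positive and pluriharmonic. Harnack's inequality therefore applies to all the $\ell_c$ with the same constants. Define the invariant function
$$s(\rho)=\inf_c\ell_c(\rho).$$

**Lemma 4.** *On $F$, the function $s$ is continuous and positive, and it is not constant on any nonempty open set.*

*Proof.* By Harnack's inequality, $s$ is continuous and its zero set is open. It suffices to prove the last assertion.

Suppose $s\equiv s_0$ on a coordinate ball $B\subset F$ centred at a generic point $\rho$. Choose curves $c_j$ with $\ell_{c_j}(\rho)\to s_0$. Harnack's inequality for $\ell_{c_j}-s_0\geq0$ shows that $d\log\lambda_{c_j}\to0$ locally uniformly on $B$. So the Hamiltonian fields of $\log\lambda_{c_j}$ also tend to zero.

The numbers $|\lambda_{c_j}(\rho)|$ are bounded. Thus, for large $j$,
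$$\Phi_{c_j}^w\rho\in B\quad\text{whenever }1\le|w|\le|\lambda_{c_j}(\rho)|.$$
The translates of this annulus under $T_{c_j}$ cover the twist orbit. So the whole orbit lies in $F$. But by Lemma 1 some $f_d$ vanishes somewhere on it, a contradiction. ∎

**Lemma 5.** *Let $\rho\in F$, and suppose $\phi_j\rho\to\sigma\in M$ for mapping classes $\phi_j$. Then $\sigma\in F$, $s(\sigma)=s(\rho)$, and $\rho$ lies in the closure of the mapping class group orbit of $\sigma$.*

*Proof.* We have $\ell_c(\sigma)\ge s(\rho)>0$ for every $c$, so $\sigma\in M^*$. By Harnack's inequality and (A), the maps $\phi_j$ are uniformly bounded near $\rho$. A subsequence converges there to a holomorphic map $\psi$ with $\psi(\rho)=\sigma$.

Since $\psi^*\omega=\omega$, the map $\psi$ is locally invertible. Hence $\phi_j^{-1}\sigma\to\rho$ along this subsequence. The assertions follow because $F$ is open and invariant and $s$ is continuous. ∎

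**Lemma 6.** *If $\sigma\in F$, no pair of pants in $S$ with essential boundary has abelian image in $\mathrm{PSL}_2\mathbb C$.*

*Proof.* Suppose $P$ is such a pair of pants. Choose a boundary curve $c$ of $P$ that is not isotopic to either of the other two. Choose a second pair of pants $P'$ on the other side of $c$. There is a curve $d=\gamma\gamma'$ crossing $c$ twice, with $\gamma\in\pi_1P$ and $\gamma'\in\pi_1P'$.

The twists of $d$ about $c$ are the curves $c^k\gamma c^{-k}\gamma'$. They all have the same image under $\sigma$. By Harnack's inequality, their lengths are bounded at a nearby generic point. Since $|\lambda_c|>1$ there, this contradicts Lemma 1. ∎

## 5. The non-liftable component

We use the theorem of Osserman and Gulliver [Os, Gu] that least-area discs in three-manifolds have no true interior branch points. We need it in the following form.

> Let $u$ be a nonconstant weakly conformal harmonic map from a closed disc to $\mathbb H^3$, of least area among Lipschitz maps with the same boundary values. Near each interior point, $u$ is a nonconstant holomorphic map followed by a conformal minimal embedding.

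**Proposition 7.** *If $\varepsilon=1$, then $F$ is empty.*

*Proof.* Suppose not.

**Step 1: choice of a character.** Let $\mathcal T\subset M$ be the set of characters whose projectivization factors through a triangle group $\langle x,y\mid x^k,y^l,(xy)^m\rangle$ with $k,l,m\geq1$. Each triangle group has finitely many characters and receives countably many homomorphisms from $\Gamma$. So $\mathcal T$ is countable.

Choose a ball in $F$ on which some $f_c^2$ is nowhere real. By Lemma 4, $s$ takes an interval of values on this ball. Choose $\rho$ in the ball with $s(\rho)\notin s(\mathcal T\cap F)$.

Let $\sigma$ lie in the closure of the mapping class group orbit of $\rho$. By Lemma 5, $\sigma\in F\setminus\mathcal T$. Also, not all squared traces of $\sigma$ are real: this closed invariant condition would pass back to $\rho$. Hence $\sigma(\Gamma)$ preserves no plane in $\mathbb H^3$.

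The group $\sigma(\Gamma)$ is irreducible and generated by loxodromics, so it is non-elementary. It is therefore Zariski dense in $\mathrm{PSL}_2\mathbb C$, regarded as a real algebraic group.

**Step 2: a least-area surface.** Let $e_0$ be the infimum of the energy $\mathcal E(u,h)$ over hyperbolic metrics $h$ on $S$ and $\rho$-equivariant maps $u:\widetilde S\to\mathbb H^3$. Take a minimizing sequence $(u_j,h_j)$. By [Do], we may take each $u_j$ harmonic.

A collar of modulus $\mu$ about a curve $c$ carries energy at least $\frac12\mu\,\ell_c(\rho)^2$. Since $s(\rho)>0$, the collar lemma bounds the systoles of the $h_j$ from below. By Mumford's compactness theorem, after changing markings and passing to a subsequence, $h_j\to h$ smoothly. The maps $u_j$ are now equivariant for representations $\rho_j$ in the mapping class group orbit of $\rho$.

The Bochner inequality and the energy bound make the $u_j$ uniformly Lipschitz. Conjugate so that they agree at a base point. After passing to a further subsequence, $\rho_j\to\sigma$ and $u_j\to u$, where $u$ is $\sigma$-equivariant and $\mathcal E(u,h)\le e_0$.

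Every smooth $\sigma$-equivariant map $u'$ is a $C^1$ limit, on a fundamental domain, of $\rho_j$-equivariant maps. So $\mathcal E(u',h')\geq e_0$ for every metric $h'$. Thus $(u,h)$ minimizes energy in both variables. It follows that $u$ is harmonic and weakly conformal [SY, SU], with area $e_0$. It is nonconstant because $\sigma$ has no fixed point.

Take $h'=u'^*g_{\mathbb H^3}+th$. Then $e_0\le\mathcal E(u',h')\le\operatorname{Area}(h')$, and letting $t\downarrow0$ gives $\operatorname{Area}(u')\ge e_0$. The same holds for Lipschitz $u'$ by approximation. So $u$ minimizes area on every disc that embeds in $S$, and the Osserman–Gulliver theorem applies.

**Step 3: there is a branch point.** The obstruction to lifting $\sigma$ to $\mathrm{SL}_2\mathbb C$ is the class $w_2$ of the bundle $u^*T\mathbb H^3/\Gamma$ over $S$. If $u$ were an immersion, this bundle would be $TS\oplus\mathbb R$, which has $w_2=0$. Since $\varepsilon=1$, the map $u$ has a branch point.

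**Step 4: factoring through an orbifold.** We use the idea of identifying equal germs [GOR]. The germs of oriented embedded minimal surfaces in $\mathbb H^3$ form a surface, which is Hausdorff by analyticity. It inherits a Riemannian metric and a complex structure.

By the Osserman–Gulliver theorem, $u$ lifts to a nonconstant equivariant holomorphic map $\pi:\widetilde S\to\Sigma$ into one component $\Sigma$ of this space. By Step 3, $\pi$ has a critical point.

Let $K$ be the stabilizer of $\Sigma$ in $\mathrm{PSL}_2\mathbb C$. An orientation-preserving isometry of $\mathbb H^3$ is determined, continuously, by its effect on one orthonormal two-frame. So $K$ is a closed subgroup of the Lie group $\mathrm{Isom}(\Sigma)$, and it injects continuously into $\mathrm{PSL}_2\mathbb C$.

The Lie algebra of $K$ is thus a real subalgebra of $\mathfrak{sl}_2\mathbb C$, of dimension at most three, normalized by $\sigma(\Gamma)$. By Zariski density it is an ideal, hence zero. Therefore $\sigma(\Gamma)$ acts properly discontinuously on $\Sigma$.

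Put $\mathcal O=\Sigma/\sigma(\Gamma)$. The induced map $\bar\pi:S\to\mathcal O$ is holomorphic and nonconstant, so $\mathcal O$ is a closed orientable orbifold. The representation $\sigma$ factors through $\pi_1^{\rm orb}\mathcal O$. Since $\sigma\notin\mathcal T$, the orbifold is not a sphere with at most three cone points. Hence it contains a simple loop that avoids the cone points and has infinite order in $\pi_1^{\rm orb}\mathcal O$.

**Step 5: a contradiction.** We may assume that some branch point of $\bar\pi$ lies over a non-cone point. To arrange this, take a small disc on which $\pi$ is $z\mapsto z^k$ with $k\geq2$. On that disc, compose $\pi$ with a homeomorphism of the image disc that fixes its boundary and moves its centre. Extend this change equivariantly. Then $\bar\pi$ remains a topological branched covering, which is all we now use.

Choose an annulus $A\subset\mathcal O$ that contains this branch value and no cone points, has core of infinite order, and has no branch values on its boundary. Let $R$ be the component of $\bar\pi^{-1}(A)$ containing the branch point.

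By Riemann–Hurwitz, $\chi(R)<0$. Each boundary curve of $R$ maps to a nonzero power of the core, so it is essential in $S$. Finally, $\sigma(\pi_1R)$ is cyclic. Thus $R$ contains a pair of pants that contradicts Lemma 6. ∎

## 6. A robust criterion for local ergodicity

Write $B_r$ for the ball of radius $r$ about $0$ in $\mathbb C^{2n}=\mathbb R^{4n}$.

**Lemma 8.** *There are finitely many affine complex-symplectic maps $\gamma_i$ of $\mathbb C^{2n}$ with the following property. Let $g_i:B_4\to\mathbb C^{2n}$ be smooth and sufficiently $C^1$-close to $\gamma_i$. If a measurable set $A$ satisfies $1_A\circ g_i=1_A$ almost everywhere on $B_4$ for every $i$, then $A$ is null or conull in $B_1$.*

*Proof.* For a function $q$ on the real cotangent bundle and an embedding $g$, define
$$(g_*q)\bigl(g(x),Dg(x)^{-T}\xi\bigr)=q(x,\xi)/|\det Dg(x)|,$$
and extend by zero.

**Step 1: compressing the cotangent bundle.** We construct the $\gamma_i$ together with smooth functions $\chi_i(x,\xi)\geq0$, defined for $\xi\neq0$. They will be homogeneous of degree zero in $\xi$, with compact $x$-support in $B_3$. For all $g_i$ close enough to $\gamma_i$, they will satisfy:

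- (i) $\sum\chi_i\ge1$ over $B_2$;
- (ii) $\sum g_{i*}\chi_i\le\frac12$, and this sum is supported over $B_1$;
- (iii) $|Dg_i(x)^{-T}\xi|\geq|\xi|$ on the support of $\chi_i$.

Identify real covectors with complex ones by taking real parts. The $2n$ cones $\{|\xi_k|>|\xi|/(2n)\}$ cover the nonzero covectors. A diagonal symplectic matrix with large $k$-th entry expands the $k$-th cone by a factor of at least two, and maps it into an arbitrarily thin cone about a complex line. Composing with a unitary symplectic matrix, we may prescribe that line.

Take a homogeneous partition of unity subordinate to these cones. Split each member into $N$ equal parts, and assign a different line to each part. We obtain symplectic matrices $L_j$ and functions $0\le\psi_j\le1/N$ with $\sum\psi_j=1$. Each $L_j^{-T}$ expands $\operatorname{supp}\psi_j$ by a factor of at least two, and the images of these supports are pairwise disjoint.

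Fix nonnegative functions $\alpha\in C_c^\infty(B_3)$ and $\beta\in C_c^\infty(B_1)$, with $\alpha=1$ on $B_2$ and $\int\beta=1$. For $t\in\mathbb C^{2n}$ put
$$\gamma_{j,t}(x)=L_jx+t,\qquad\chi_{j,t}(x,\xi)=2\alpha(x)\beta(L_jx+t)\psi_j(\xi).$$
Since $\det L_j=1$ and the image cones are disjoint,
$$\sum_j\int\chi_{j,t}\,dt=2\alpha,\qquad\sum_j\int(\gamma_{j,t})_*\chi_{j,t}\,dt\le\frac2N\,\sup\beta\int\alpha .$$
Choose $N$ so that the last quantity is at most $1/4$. Replace the integrals by sufficiently fine Riemann sums. This gives a finite family satisfying (i)–(iii) with strict margins, so the conditions persist under $C^1$-small perturbations.

**Step 2: regularity of invariant sets.** We may assume that $A$ is bounded. Put $u=1_A$ and
$$I(q)=\operatorname{Re}\langle q(x,D)u,u\rangle_{L^2}.$$
We use two standard facts [Hö, §18.1]. They hold uniformly for real symbols $q$ in a bounded subset of $S^1_{1,0}$ with $x$-support in $B_3$.

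- The sharp Gårding inequality: if $q\geq0$, then $I(q)\geq-C$.
- Change of variables and pseudolocality: since $u\circ g_i=u$ on $B_4$, we have $|I(q)-I(g_{i*}q)|\le C$.

Let $\varphi$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $0<\nu<1$ set
$$w_\nu(\xi)=\varphi(|\xi|)\frac{|\xi|}{1+\nu|\xi|}.$$
These symbols are nondecreasing in $|\xi|$ and form a bounded family in $S^1_{1,0}$. Each one individually has order zero.

Choose $\theta\in C_c^\infty(B_2)$ with $0\le\theta\le1$ and $\theta=1$ on $B_1$. By (i)–(iii),
$$\theta^2w_\nu\le\sum_i\chi_iw_\nu,\qquad\sum_ig_{i*}(\chi_iw_\nu)\le\tfrac12\theta^2w_\nu .$$
The two facts above now give
$$I(\theta^2w_\nu)\le\tfrac12I(\theta^2w_\nu)+C',$$
with $C'$ independent of $\nu$. Since $I(\theta^2w_\nu)$ is finite, it is at most $2C'$.

The commutators $[\theta,w_\nu(D)]$ are uniformly bounded on $L^2$. So $\int w_\nu|\widehat{\theta u}|^2$ is uniformly bounded. Letting $\nu\downarrow0$ gives $\theta u\in H^{1/2}$. As $u$ takes only the values $0$ and $1$, this implies
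$$\iint_{B_1\times B_1}\frac{|u(x)-u(y)|}{|x-y|^{4n+1}}\,dx\,dy<\infty .$$
A measurable function on a ball in $\mathbb R^{4n}$ with this property is almost everywhere constant [Br]. ∎

## 7. An ergodic open set

**Proposition 9.** *There is a nonempty open set $W\subset M^*$ in which every $G$-invariant measurable set is null or conull.*

We find the maps required by Lemma 8 by rescaling twice near a representation with finite image.

Identify $\mathrm{SU}(2)$ with the unit quaternions, and let $a_1,b_1,\dots,a_g,b_g$ be standard generators of $\pi_1S^\circ$. Define $\rho_0$ by
$$\rho_0(a_1)=\mathbf i,\qquad\rho_0(b_1)=\mathbf j^{\,\varepsilon},\qquad\rho_0(a_2)=\tfrac12(1+\mathbf i+\mathbf j+\mathbf k),$$
sending all other generators to $1$. Then $\rho_0\in M^*$. Its image is the binary tetrahedral group, which consists of the quaternion group $Q_8$ and the sixteen elements $\frac12(\pm1\pm\mathbf i\pm\mathbf j\pm\mathbf k)$.

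By (A), some $2n$ functions $f_c-f_c(\rho_0)$ are holomorphic coordinates at $\rho_0$. In these coordinates the unitary locus is locally $\mathbb R^{2n}$. Hence the elements of the stabilizer $G_0$ of $\rho_0$ in $G$ have real Taylor coefficients. The form $\omega_0=\omega(\rho_0)$ is real, and after a real linear change of coordinates it is standard. Let $\Lambda\le\mathrm{Sp}(2n,\mathbb R)$ be the group of derivatives of $G_0$ at $\rho_0$.

**Lemma 10.** *The group $\Lambda$ is Zariski dense in $\mathrm{Sp}(2n,\mathbb R)$.*

*Proof.* By (A), the real vectors $v_c=H_c(\rho_0)$, for nonseparating $c$, span $\mathbb R^{2n}$. If $v_c\neq0$ then $\rho_0(c)\neq\pm1$. Choose $N>0$ divisible by $12$ with $T_c^N\in G$. By (B), $T_c^N$ fixes $\rho_0$ and has derivative
$$v\mapsto v+\frac{N}{f_c(\rho_0)^2-4}\,df_c(v)\,v_c .\tag{7.1}$$
This is a nontrivial transvection. So the Lie algebra $\mathfrak h$ of the Zariski closure contains $v_c^2\in\mathrm{Sym}^2\mathbb R^{2n}\cong\mathfrak{sp}(2n,\mathbb R)$.

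Join two nonzero vectors $v_c,v_d$ by an edge when $\omega_0(v_c,v_d)\neq0$. It suffices to show that this graph is connected. Indeed, the formula
$$[uv,w^2]=2\omega_0(u,w)\,vw+2\omega_0(v,w)\,uw$$
then shows, by induction along shortest paths, that $\mathfrak h$ contains every product $v_cv_d$.

Let $\chi:\Gamma\to\mathbb Z/3$ be $\rho_0$ modulo $Q_8$, and call $c$ *good* if $\chi(c)\neq0$. Good curves are nonseparating. If $c$ and $d$ meet once, then (2.1) gives
$$\omega_0(v_c,v_d)=\pm4\langle\operatorname{Im}\rho_0(c),\operatorname{Im}\rho_0(d)\rangle .$$
This is nonzero if $c$ is good and $\rho_0(d)\neq\pm1$. The reason is that $(\pm1,\pm1,\pm1)$ is orthogonal neither to a coordinate vector nor to another vector of the same form.

The curves meeting a given nonseparating curve once generate $H_1(S;\mathbb Z)$, so one of them is good. It remains to connect any two non-isotopic good curves $c,c'$. We use induction on $i(c,c')$.

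- If $i(c,c')=1$, they are adjacent.
- If $i(c,c')=0$, choose $d$ meeting each of them once. One of $d$ and $T_cd$ is good, and it is adjacent to both.
- If $i(c,c')\geq2$, take an arc of $c'$ between consecutive intersection points. Joining it to the two complementary arcs of $c$ gives two simple curves whose homology classes sum to $[c]$. Each meets $c$ at most once, and meets $c'$ fewer than $i(c,c')$ times. One of them is good, so induction applies. ∎

**Lemma 11.** *Some element of $G_0$ has derivative the identity at $\rho_0$, but has nontrivial germ there.*

*Proof.* We first find crossing curves $c,d$ such that suitable powers of their twists have commuting derivatives.

If $\varepsilon=1$, take $c=a_1$ and $d=b_1$. Then $\omega_0(v_c,v_d)=0$, so the transvections (7.1) commute.

If $\varepsilon=0$, then $\rho_0$ factors through the fundamental group of a handlebody in which all the $b_i$ bound discs. The irreducible characters of this free group form a Lagrangian submanifold through $\rho_0$. Take two crossing meridians $c,d$. Their twists fix this submanifold pointwise, and linear symplectic maps fixing a common Lagrangian subspace pointwise commute.

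For large suitably divisible $N$, the element $\phi=[T_c^N,T_d^N]$ therefore lies in $G_0$ and has trivial derivative. High powers of twists about crossing curves generate a free group of rank two. So $\phi$ has infinite order in $\mathrm{Mod}(S)$, and hence moves the isotopy class of some curve $e$.

There is a curve $e'$ with $i(e',e)=0<i(e',\phi e)$. By Lemma 1, $H_{e'}$ annihilates $f_e$ but not $f_{\phi e}$. So $\phi$ acts nontrivially on the connected complex manifold $M^*$, and its germ is nontrivial. ∎

*Proof of Proposition 9.* **Step 1: leading terms.** For a polynomial $h$, let $Z_h$ be its $\omega_0$-Hamiltonian field. For $k\geq3$, let $\mathcal L_k$ be the set of real homogeneous polynomials $h$ of degree $k$ such that some $\phi\in G_0$ has the form
$$\phi(x)=x+Z_h(x)+O(|x|^k).\tag{7.2}$$
If $\phi\in G_0$ is tangent to the identity, the lowest-order term of $\phi^*\omega=\omega$ shows that its leading nonlinear term is $\omega_0$-Hamiltonian. So by Lemma 11, some $\mathcal L_k$ is nonzero.

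Conjugation shows that $\mathcal L_k$ is $\Lambda$-invariant. Symmetric powers are irreducible representations of the symplectic group. By Lemma 10, a nonzero $\mathcal L_k$ therefore spans all real homogeneous polynomials of degree $k$.

Taking commutators gives $\{\mathcal L_k,\mathcal L_k\}\subset\mathcal L_{2k-2}$, so $\mathcal L_{2k-2}$ is then nonzero too. Thus $\mathcal L_k$ spans for infinitely many $k$. Put $\mathcal L=\bigcup_k\mathcal L_k$.

**Step 2: first rescaling.** For $\phi$ as in (7.2) and real $\tau\downarrow0$,
$$\tau^{-1}\phi(\tau x)=x+\tau^{k-2}Z_h(x)+O(\tau^{k-1})$$
locally uniformly on $\mathbb C^{2n}$. By the convergence of Euler's method, the $\lfloor t\tau^{2-k}\rfloor$-th iterate converges to the time-$t$ flow of $Z_h$. This holds for each real $t$, locally uniformly on the domain of that flow.

Let $\mathcal P$ be the set of finite compositions of local real-time flows of the fields $Z_h$, $h\in\mathcal L$. It follows that each member of $\mathcal P$ is a locally uniform limit, as $\tau\downarrow0$, of maps $\tau^{-1}\phi_\tau(\tau x)$ with $\phi_\tau\in G_0$. All these maps are holomorphic, so the convergence is also $C^1$.

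**Step 3: arbitrary derivatives at a non-real point.** Let $\Omega$ be the open set of $x\in\mathbb C^{2n}$ for which $x$ and $\bar x$ are linearly independent over $\mathbb C$. We claim that at any $x\in\Omega$, every holomorphic 2-jet is the jet of an element of the real span of $\mathcal L$.

Choose complex linear coordinates $(m,z_2,\dots,z_{2n})$ with $m(x)=1$, $m(\bar x)=0$ and $z_j(x)=0$. Take a spanning degree $k\geq5$, a multi-index $\mu$ with $|\mu|\le2$, and $C\in\mathbb C$. The polynomial $P=Cz^\mu m^{k-|\mu|}$ vanishes to order at least three at $\bar x$. So the polynomial
$$y\mapsto P(y)+\overline{P(\bar y)},$$
which has real coefficients, has the same 2-jet at $x$ as $P$. Three distinct powers of $m$ span all 2-jets in the variable $m$ at $m=1$. Using three spanning degrees proves the claim.

Consequently, the lifts of the fields $Z_h$, $h\in\mathcal L$, span every real tangent space of the symplectic frame bundle $\Omega\times\mathrm{Sp}(2n,\mathbb C)$. The orbits of their local flows are therefore open. Each fibre of this bundle is connected, so it lies in one orbit.

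Fix $x\in\Omega$. We conclude that every $L\in\mathrm{Sp}(2n,\mathbb C)$ is the derivative at $x$ of a member of $\mathcal P$ that fixes $x$.

**Step 4: second rescaling.** Use the coordinate $z\mapsto x+rz$, and let $r\downarrow0$. A map fixing $x$ with derivative $L$ converges to $z\mapsto Lz$. The time-$rt$ flow of $Z_h$ converges to translation by $tZ_h(x)$, and these vectors span $\mathbb C^{2n}$ over $\mathbb R$. Hence every affine complex-symplectic map is a limit on $B_5$ of rescaled members of $\mathcal P$.

Apply this to the finitely many maps $\gamma_i$ of Lemma 8. First fix a small $r$, and then a small $\tau$. In the chart $z\mapsto\tau(x+rz)$, suitable elements of $G$ are as $C^1$-close to the $\gamma_i$ on $B_4$ as we wish. By Lemma 8, the image $W$ of $B_1$ has the required property. ∎

## 8. Proof of the Theorem and the Corollary

**(1)** Let $W$ be given by Proposition 9, and put $U=GW$. This set is open and invariant. Since $G$ is countable, the action on $U$ is ergodic.

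Suppose $W$ met $F$. By Lemma 4, for a suitable $t$ it would meet both of the disjoint invariant open sets $F\cap\{s<t\}$ and $F\cap\{s>t\}$. This contradicts Proposition 9. Thus $U\subset J$, and Proposition 3 gives $\overline U=J$. Let $U_\varepsilon$ be the image of $U$ in $X_\varepsilon$.

**(2)** Let $B$ be an open set meeting $J$. Then $GB\cap U$ is nonempty, open and invariant. By ergodicity it is conull in $U$, and hence dense in $J$. Now intersect the sets $GB\cap J$ over those members $B$ of a countable base that meet $J$. The intersection is exactly the set of points whose orbit closure is $J$. It is a dense $G_\delta$ in $J$ and is conull in $U$.

**(3)** Unitary characters have no loxodromic elements, so those in $X_0$ lie in $J_0$. One-sided maximal cusps are dense in $\partial\mathcal Q$ [SS, Theorem 4.1], and each sends a simple curve to a parabolic element. Hence $\partial\mathcal Q\subset J_0$. By Lemma 5, the orbit closure of a point outside $J_0$ is disjoint from $J_0$.

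**(4)** This is Proposition 7, combined with (1) and (2). ∎

For the corollary, $D$ meets some $J_\varepsilon$. So $D\cap U_\varepsilon$ is a nonempty open set, and by (2) it contains a dense orbit. An invariant continuous function is constant on this set. An invariant real-analytic function is therefore constant on the connected manifold $D$. ∎

## References

- [Br] H. Brezis, *How to recognize constant functions. Connections with Sobolev spaces*, Russian Math. Surveys 57 (2002).
- [Ca] R. Canary, *Dynamics on character varieties: a survey*, arXiv:1306.5832.
- [DD] J. DeWitt and D. Dolgopyat, *Conservative coexpanding on average diffeomorphisms*, arXiv:2503.06855.
- [DDZ] J. DeWitt, D. Dolgopyat and Z. Zhang, *Ergodicity of (co)expanding on average random dynamical systems*, arXiv:2605.21199.
- [DK] DeBlois and Kent, *Surface groups are frequently faithful*, Duke Math. J. 131 (2006).
- [Do] S. Donaldson, *Twisted harmonic maps and the self-duality equations*, Proc. London Math. Soc. 55 (1987).
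- [G1] W. Goldman, *Invariant functions on Lie groups and Hamiltonian flows of surface group representations*, Invent. Math. 85 (1986).
- [G2] W. Goldman, *Topological components of spaces of representations*, Invent. Math. 93 (1988).
- [G3] W. Goldman, *Ergodic theory on moduli spaces*, Ann. of Math. 146 (1997).
- [GM] T. Gelander and Y. Minsky, *The dynamics of Aut(Fₙ) on redundant representations*, Groups Geom. Dyn. 7 (2013).
- [GOR] R. Gulliver, R. Osserman and H. Royden, *A theory of branched immersions of surfaces*, Amer. J. Math. 95 (1973).
- [Gu] R. Gulliver, *Regularity of minimizing surfaces of prescribed mean curvature*, Ann. of Math. 97 (1973).
- [GX] W. Goldman and E. Xia, *Ergodicity of mapping class group actions on SU(2)-character varieties*, arXiv:0901.1402.
- [Hi] N. Hitchin, *The self-duality equations on a Riemann surface*, Proc. London Math. Soc. 55 (1987).
- [Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.
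- [Le] M. Lee, *Dynamics on the PSL(2,ℂ)-character variety of a twisted I-bundle*, Groups Geom. Dyn. 9 (2015).
- [Li] Y. Lin, *Goldman's ergodicity conjecture and branched developing maps*, arXiv:2611.20374.
- [LR] F. Loray and J. Rebelo, *Minimal, rigid foliations by curves on ℂℙⁿ*, J. Eur. Math. Soc. 5 (2003).
- [MW] J. Marché and M. Wolff, *The modular action on PSL₂(ℝ)-characters in genus 2*, Duke Math. J. 165 (2016).
- [Os] R. Osserman, *A proof of the regularity everywhere of the classical solution to Plateau's problem*, Ann. of Math. 91 (1970).
- [RBC] A. Rapinchuk, V. Benyash-Krivetz and V. Chernousov, *Representation varieties of the fundamental groups of compact orientable surfaces*, Israel J. Math. 93 (1996).
- [RR] J. Rebelo and R. Roeder, *Dynamics of groups of automorphisms of character varieties and Fatou/Julia decomposition for Painlevé 6*, arXiv:2104.09256.
- [SS] J. Souto and P. Storm, *Dynamics of the mapping class group action on the variety of PSL₂ℂ characters*, Geom. Topol. 10 (2006), 715–736.
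- [SU] J. Sacks and K. Uhlenbeck, *Minimal immersions of closed Riemann surfaces*, Trans. Amer. Math. Soc. 271 (1982).
- [SY] R. Schoen and S.-T. Yau, *Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature*, Ann. of Math. 110 (1979).
- [Wa] X. Wan, *Ergodicity of the mapping class group action on components with small nonzero Euler number*, arXiv:2611.34353.
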